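\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Random polynomials with arbitrary sets of coefficients]{Irreducibility of random polynomials: arbitrary sets of coefficients}
\author{Claude}
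\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a polynomial of degree $n$ with $A(0)\neq0$ whose coefficients are independent random integers of size at most $\exp(n^{1/1000})$. We prove that $A$ is irreducible with probability $1-O(n^{-1/2})$ if each coefficient is uniformly distributed on its own set of at least $N_0$ integers, where $N_0$ is an absolute constant. The sets need not be dense, well distributed in residue classes or related to each other, and $A$ need not be monic.

If the coefficients have a common law, which may depend on $n$, we only need its atoms to be bounded away from $1$. This covers coefficients $\pm1$, as well as coefficients that are squares. All results are unconditional.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Main results and plan of their proof}

\section{Introduction}

How little do we need to know about the coefficients of a random polynomial in order to conclude that it is irreducible? Van der Waerden \cite{vdW} treated polynomials of fixed degree with coefficients in a long interval. The problem changes character when the degree grows and each coefficient takes only a few values. Its best known instance is the conjecture of Odlyzko and Poonen \cite{OP} that almost all $0,1$ polynomials with constant term $1$ are irreducible.

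Konyagin \cite{Kon} ruled out factors of degree up to $cn/\log n$ in that model. Bary-Soroker and Kozma \cite{BSK} proved irreducibility for coefficients in $\{1,\dots,210\}$. Bary-Soroker, Koukoulopoulos and Kozma \cite{BSKK} proved it for all measures whose Fourier transform is small enough modulo four primes. Their condition holds for any $35$ or more consecutive integers, and for subsets of $[-H,H]$ with at least $H^{4/5}(\log H)^2$ elements when $H$ is large. It fails for $\{-1,1\}$ and for the squares. Breuillard and Varj\'u \cite{BV} handled coefficients with an arbitrary non-degenerate common law, assuming the Riemann Hypothesis for Dedekind zeta functions. Recently, Kogler \cite{Kog} proved the Odlyzko--Poonen conjecture unconditionally. His key estimate is specific to $0,1$ polynomials, and he has announced work on further cases.

We show here that no arithmetic information about the coefficients is needed. Throughout, irreducibility is understood over $\Q$.

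\begin{thm}\label{thm:sets}
There is an absolute constant $N_0$ with the following property. Let $\CN_1,\dots,\CN_{n-1}$ be arbitrary sets of at least $N_0$ integers each, and let $a_0,a_n$ be non-zero integers. Suppose that all these integers have absolute value $\le\exp(n^{1/1000})$. If the $a_j\in\CN_j$ are chosen uniformly and independently, then $a_nT^n+\cdots+a_1T+a_0$ is irreducible with probability $1-O(n^{-1/2})$.
\end{thm}

The conditional theorem of \cite{BV} does not contain Theorem \ref{thm:sets}, because it requires $a_1,\dots,a_{n-1}$ to have the same law.

Our method applies to general probability measures $\mu_1,\dots,\mu_{n-1}$ on $\Z$. From now on,
\[
A(T)=a_nT^n+a_{n-1}T^{n-1}+\cdots+a_0,
\]
where $a_0,a_n$ are prescribed non-zero integers and $a_1,\dots,a_{n-1}$ are independent, with $a_j$ of law $\mu_j$. Our bounds are uniform in $a_0$ and $a_n$, so these two may also be random, provided that they are non-zero and independent of the other coefficients. We write $\|\mu\|_\infty=\max_a\mu(a)$. Given $\eps\in(0,1/2]$, we call $A$ \emph{$\eps$-admissible} if
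\begin{enumerate}
\item (size of the coefficients) $|a_j|\le\exp(n^{1/1000})$ almost surely, for $0\le j\le n$;
\item (non-degeneracy) $\|\mu_j\|_\infty\le1-\eps$ for $0<j<n$.
\end{enumerate}
It turns out that only the outermost coefficients have to take many values.

\begin{thm}\label{thm:general}
For each $\eps\in(0,1/2]$ there is $\rho=\rho(\eps)>0$ such that the following holds. If $A$ is $\eps$-admissible and $\|\mu_j\|_\infty\le\rho$ whenever $\min\{j,n-j\}\le2n^{1/10}$, then
\[
\P(A\text{ is reducible})\ll_\eps n^{-1/2}.
\]
\end{thm}

When the measures are equal, the condition on the outermost ones can be dropped.

\begin{thm}\label{thm:iid}
If $A$ is $\eps$-admissible and $\mu_1=\cdots=\mu_{n-1}$, then
\[
\P(A\text{ is reducible})\ll_\eps n^{-1/2}.
\]
\end{thm}

Thus the coefficients may be drawn uniformly from any one set of two or more integers of admissible size. For $\{-1,1\}$, irreducibility with high probability was obtained along a special sequence of degrees in \cite{BHKP}.

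The order $n^{-1/2}$ is best possible, as the event $A(1)=0$ shows when the coefficients are $\pm1$ and $n$ is odd. Cyclotomic factors are the only obstruction of polynomial size.

\begin{thm}\label{thm:cyclo}
In the setting of Theorems \ref{thm:sets}--\ref{thm:iid}, with probability $1-O_\eps(\exp(-n^{1/1000}))$, every irreducible factor of $A$ of degree $\le n/2$ is cyclotomic. (For Theorem \ref{thm:sets}, we take $\eps=1/2$.)
\end{thm}

In \cite{BSKK}, four primes are needed for irreducibility, but only one is needed to pass from irreducibility to a large Galois group. This gives the following consequence.

\begin{cor}\label{cor:galois}
In the setting of Theorems \ref{thm:sets}--\ref{thm:iid}, suppose that $a_n=1$ and that $1/3\le\mu_j(2\Z)\le2/3$ for all $j$. Then the Galois group of $A$ is $\mathcal A_n$ or $\mathcal S_n$ with probability $1-O_\eps(n^{-c})$, where $c>0$ is absolute.
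\end{cor}

This applies to any $N\ge2$ consecutive integers and to the first $N\ge2$ squares, subject to the size condition. For fixed measures of large entropy, Blachar, Breuillard and Kozma \cite{BBK} have recently shown how to exclude $\mathcal A_n$.

\begin{rem}
We expect that admissibility alone implies irreducibility with high probability, but we have not proved this. Remark \ref{rem:limit} locates the difficulty. Nor do we determine the Galois group beyond Corollary \ref{cor:galois}. We have not optimized $N_0$ or the exponent $1/1000$; under its Fourier hypothesis, \cite{BSKK} allows the exponent $1/3$.
\end{rem}

\subsection*{Notation}
Implied constants are absolute, except for the dependence shown by subscripts. In all proofs, $n$ is sufficiently large in terms of $\eps$. We fix the parameters
\[
X=\lceil n^{1/1000}\rceil,\quad H=e^X,\quad m=2X,\quad k=X^{100},\quad \ell=X^{101},\quad \delta=X^{-103},\quad Y=X^{402},
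\]
so that $X^{1000}\sim n$ and $(n+1)^3H\le e^m$. The other recurring symbols are listed below.

\begin{list}{}{\setlength{\labelwidth}{5em}\setlength{\leftmargin}{5.6em}\renewcommand{\makelabel}[1]{#1\hfil}}
\item[$\CP(n)$] The set of $F\in\Z[T]$ of degree $n$ with $F(0)\ne0$ and all coefficients in $[-H,H]$.
\item[$F^*$] The reversed polynomial $T^{\deg F}F(1/T)$.
\item[$\|F\|_s$] The $\ell^s$ norm of the coefficients of $F$.
\item[$M(F)$] The Mahler measure $|a|\prod_i\max\{1,|\beta_i|\}$, where $a$ is the leading coefficient of $F$ and $\beta_1,\beta_2,\dots$ are its complex roots, ordered so that $|\beta_1|\ge|\beta_2|\ge\cdots$.
\item[$M_k(F)$] The partial Mahler measure $|a|\prod_{i\le k}\max\{1,|\beta_i|\}$.
\item[$q^\pm(F)$] The greatest common divisor of the $\ell+1$ highest ($+$) or lowest ($-$) coefficients of $F$.
\item[$v$] A place of $\Q$. Roots at $v$ are taken in $\C$ or in $\overline{\Q}_p$, and $|p|_p=1/p$.
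\item[$\sigma(\mu)$] The spread of $\mu$; see \S\ref{sec:roots}.
\end{list}

\section{Outline of the proofs}

We must show that $A$ is unlikely to have an irreducible factor of degree $d\le n/2$. The argument depends on whether $d$ is below or above $n^{0.99}$.

\subsection{Excluding factors of small degree}
Here we follow Konyagin \cite{Kon}; see also \cite{BV} and \cite[\S7]{BSKK}.

\begin{prop}\label{prop:small}
Let $A$ be $\eps$-admissible.
\begin{enumerate}
\item The probability that $A$ has a non-cyclotomic irreducible factor of degree $\le n^{0.99}$ is $\ll_\eps e^{-X}$.
\item The probability that $A$ has a cyclotomic factor of degree $\le n/2$ is $\ll_\eps n^{-1/2}$.
\end{enumerate}
\end{prop}

\subsection{Excluding factors of large degree}
We compare the factors of nearby polynomials. Here is the idea, in the monic case. Let $F_1$ and $F_2$ differ by a polynomial of low degree and of norm $W$. A root $\beta$ of $F_1$ outside the unit circle then lies within about $|\beta|^{-n}$ of a root of $F_2$.

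Suppose that $B_1|F_1$ and $B_2|F_2$ are coprime, have degree $d$, and select the same subset $S$ of the $k$ largest roots. Put $\gamma=\sum_{\beta\in S}\log|\beta|$, and consider the logarithm of their resultant. The matched pairs of roots contribute $-n\gamma$. The pairs with just one root in $S$ contribute $2d\gamma$. The remaining roots lie in a lemniscate of capacity about $(W/M_k(F_1))^{1/n}$. On average over many pairs, we thus expect that
\[
0\le\log|\mathrm{Res}(B_1,B_2)|\le-(n-2d)\gamma+\frac{d^2}{n}\Big(\log\frac{W}{M_k(F_1)}+O(1)\Big).
\]
This is impossible if $d\le n/2$ and $W$ is much smaller than $M_k(F_1)$. As there are only $2^k$ sets $S$, not many more than $2^k$ polynomials near $F_1$ can have such a factor.

To allow arbitrary leading coefficients, we work at all places at once. By Gauss's lemma, the roots $\beta$ of a non-zero $F\in\Z[T]$ with leading coefficient $a$ satisfy $\sum_\beta\log^+|\beta|_p\le-\log|a|_p$. Hence
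\begin{equation}\label{eq:mass}
\sum_v\sum_{\beta}\log^+|\beta|_v\le\log M(F)\le\log\|F\|_1 .
\end{equation}

\begin{dfn}
A root $\beta$ of $F\in\CP(n)$ at the place $v$ is \emph{large} if $|\beta|_v\ge e^\delta$. We call $F$ \emph{separated} if $|F'(\beta)|_v\ge e^{-Y}|\beta|_v^n$ for every place $v$ and every large root $\beta$ at $v$.
\end{dfn}

By \eqref{eq:mass}, a polynomial $F\in\CP(n)$ has at most $m/\delta$ large roots over all places, and they satisfy $|\beta|_v\le e^m$. They occur only at $\infty$ and at the primes dividing the leading coefficient, which makes at most $m$ places.

The core of the paper is the following deterministic statement.

\begin{prop}\label{prop:key}
Let $\CF\subset\CP(n)$ be a set of separated polynomials, and let $F_0\in\CF$, $q\in\Z_{\ge1}$ and $W>0$. Assume that:
\begin{enumerate}
\item for each $F\in\CF$, the polynomial $F-F_0$ lies in $q\Z[T]$, has degree $\le\ell$, and satisfies $\|F-F_0\|_2\le W$;
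\item $M_k(F_0)/q^+(F_0)\ge e^7W/q$.
\end{enumerate}
Then at most $n^22^kH$ members of $\CF$ have an irreducible factor of degree in $[n^{0.99},n/2]$.
\end{prop}

Sorting factors according to the branches at infinity that they contain is the idea behind Runge's method and the irreducibility theorems derived from Weil's decomposition theorem; see Bombieri \cite{Bom}. The determinant estimate that we use goes back to Fekete \cite{Fek}, and our choice of basis resembles that of Coppersmith \cite{Cop}.

\subsection{Controlling the large roots}\label{sec:roots}
To apply Proposition \ref{prop:key}, we need two properties of a typical $A$.

\begin{prop}\label{prop:sep}
An $\eps$-admissible $A$ is separated with probability $1-O_\eps(e^{-X})$.
\end{prop}

Let $a,a'$ be independent samples from a measure $\mu$ with $\|\mu\|_\infty\le1-\eps$. The \emph{spread} $\sigma(\mu)$ is the least integer $s\ge1$ such that $\P(0<|a-a'|\le s)\ge\frac12\P(a\ne a')$. Since $\P(a\neq a')\ge\eps$, we have
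\begin{equation}\label{eq:spread}
\P\big(0<|a-a'|\le\sigma(\mu)\big)\ge\eps/2
\quad\text{and}\quad
\P\big(|a-a'|\ge\sigma(\mu)\big)\ge\eps/2.
\end{equation}

\begin{prop}\label{prop:mahler}
There is an absolute constant $c_0\in(0,1]$ with the following property. Let $A$ be $\eps$-admissible, let $\sigma\ge1$, and suppose that at least $k/2$ of the measures $\mu_{n-1},\dots,\mu_{n-k}$ have spread $\ge\sigma$. Then
\[
M_k(A)\ge c_0\sigma\sqrt{\eps k}
\]
with probability $1-O_\eps(e^{-X})$.
\end{prop}

\subsection{A master theorem}
We now need many more than $2^k$ polynomials within distance $c\sigma\sqrt k$ of $A$, for a small $c$. We obtain them by resampling a small multiple of $k$ coefficients. This gives enough choices if each coefficient has many possible values, or if there are many positions from which to choose.

\begin{thm}\label{thm:master}
There is an absolute constant $C_1$ with the following property. Let $A$ be $\eps$-admissible with $n\ge n_0(\eps)$. Suppose that there are an integer $b\in[1,X]$ and numbers $\sigma^-,\sigma^+\ge1$ such that:
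\begin{enumerate}
\item (enough choices) $\|\mu_j\|_\infty\le b\,e^{-C_1/\eps^2}$ whenever $\min\{j,n-j\}\le bk$;
\item (lower end) at least half of $\mu_1,\dots,\mu_k$ have spread $\ge\sigma^-$, and at least half of $\mu_1,\dots,\mu_{bk}$ have spread $\le\sigma^-$;
\item (upper end) at least half of $\mu_{n-1},\dots,\mu_{n-k}$ have spread $\ge\sigma^+$, and at least half of $\mu_{n-1},\dots,\mu_{n-bk}$ have spread $\le\sigma^+$.
\end{enumerate}
Then, with probability $1-O_\eps(e^{-X})$, every irreducible factor of $A$ of degree $\le n/2$ is cyclotomic.
\end{thm}

\begin{proof}
Let $\CE$ be the set of separated $F\in\CP(n)$ that have an irreducible factor of degree in $[n^{0.99},n/2]$ and that satisfy
\begin{equation}\label{eq:E}
M_k(F)\ge c_0\sigma^+\sqrt{\eps k}
\qquad\text{and}\qquad
\frac{\sigma^+}{q^+(F)}\ge\frac{\sigma^-}{q^-(F)}.
\end{equation}
Replacing $A$ by $A^*$ preserves the hypotheses and the degrees of the factors, and it interchanges the two sides of the last inequality. In view of Propositions \ref{prop:small}(a), \ref{prop:sep} and \ref{prop:mahler}, it therefore suffices to prove that $\P(A\in\CE)\ll_\eps e^{-X}$.

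Set $c_1=(c_0e^{-7}/2)^2$, $C_1=16/c_1$ and $t=\lfloor c_1\eps k\rfloor$. By (b), there are disjoint sets $J_1,\dots,J_t\subset\{1,\dots,bk\}$, each of size $b$, with $\sigma(\mu_j)\le\sigma^-$ for all their elements $j$.

We sample our polynomial in two stages. First, let $A^0=\sum a_j^0T^j$ have the law of $A$. Then, independently for each $i\le t$, choose $j\in J_i$ uniformly, draw $a'$ from $\mu_j$, and replace $a_j^0$ by $a'$ if $|a'-a_j^0|\le\sigma^-$. The pair $(a_j^0,a')$ is exchangeable and the condition is symmetric. So the resulting polynomial again has the law of $A$, and we call it $A$.

By \eqref{eq:spread}, each of the $t$ steps changes a coefficient with probability $\ge\eps/2$, and these events are independent. By Chernoff's bound, $A$ and $A^0$ differ in at least $\eps t/4$ coefficients with probability $\ge1-e^{-\eps t/16}$. On the other hand, given $A^0$, each specific change in one step has probability $\le e^{-C_1/\eps^2}$ by (a). Hence each specific outcome with at least $\eps t/4$ changes has conditional probability
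\begin{equation}\label{eq:atom}
\le\exp\big(-C_1t/(4\eps)\big)\le e^{-2k}.
\end{equation}

Fix $A^0$ and an integer $q\in[1,H]$. Let $\CF$ be the set of possible outcomes $F\in\CE$ with $q^-(F)=q$. The difference of two members of $\CF$ lies in $q\Z[T]$, has degree $\le bk\le\ell$, and has norm at most $W:=2\sigma^-\sqrt t$. Moreover, \eqref{eq:E} shows that every $F_0\in\CF$ satisfies
\[
\frac{M_k(F_0)}{q^+(F_0)}\ge\frac{c_0\sigma^-\sqrt{\eps k}}{q}\ge\frac{e^7W}{q}.
\]
Proposition \ref{prop:key} gives $\#\CF\le n^22^kH$. Summing over $q$ and using \eqref{eq:atom}, we find that
\[
\P(A\in\CE)\le e^{-\eps t/16}+n^22^kH^2e^{-2k}\ll_\eps e^{-X}.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:limit}
Conditions (b) and (c) always hold for $b=1$, but (a) then requires small atoms. The case that escapes us is that of measures with large atoms whose spreads keep growing as $j$ moves inwards from an end.
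\end{rem}

\subsection{Summary}
In \S\ref{sec:deduce} we derive the results of the introduction from Theorem \ref{thm:master}. Propositions \ref{prop:sep} and \ref{prop:mahler} are proved in \S\ref{sec:sep} and \S\ref{sec:mahler}. Proposition \ref{prop:small} is proved in \S\ref{sec:small}, and Proposition \ref{prop:key} in \S\S\ref{sec:equi}--\ref{sec:key}.

\section{Deduction of Theorems \ref{thm:sets}--\ref{thm:cyclo} from Theorem \ref{thm:master}}\label{sec:deduce}

The conclusion of Theorem \ref{thm:master} is that of Theorem \ref{thm:cyclo}. Together with Proposition \ref{prop:small}(b), it implies that $A$ is reducible with probability $\ll_\eps n^{-1/2}$. It remains to check the hypotheses in each setting.

\subsection{Proof of Theorems \ref{thm:sets} and \ref{thm:general}}
Take $\rho=e^{-C_1/\eps^2}$ and $b=1$. Let $\sigma^-$ be a median of the spreads of $\mu_1,\dots,\mu_k$, and let $\sigma^+$ be a median of those of $\mu_{n-1},\dots,\mu_{n-k}$. Then (b) and (c) hold, and so does (a) because $k\le2n^{1/10}$. Theorem \ref{thm:sets} is the case $\eps=1/2$, with $N_0=\lceil e^{4C_1}\rceil$.\qed

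\subsection{Proof of Theorem \ref{thm:iid}}
Take $b=\lceil e^{C_1/\eps^2}\rceil$ and $\sigma^\pm=\sigma(\mu_1)$.\qed

\subsection{Proof of Corollary \ref{cor:galois}}
We use Propositions 2.3 and 2.4 of \cite{BSKK} with the single prime $2$, and with $s=1$ and $\gamma=1/2$ in the notation of that paper. Together they state the following. Suppose that $A$ is monic and that, for $0<j<n$,
\[
1+|2\mu_j(2\Z)-1|\le(1-n^{-1/10})\sqrt2
\quad\text{and}\quad
\mu_j(2\Z)\le1-(\log n)^{-2}.
\]
Then the probability that $A$ is irreducible with Galois group other than $\mathcal A_n$ and $\mathcal S_n$ is $O(n^{-c})$. Both conditions hold for large $n$, since $4/3<\sqrt2$.\qed

\part{The large roots of a random polynomial}

In this part, $A$ is $\eps$-admissible and $f=A^*$. The large roots of $A$ are the reciprocals of the roots $z$ of $f$ with $|z|_v\le e^{-\delta}$.

\section{Separation}\label{sec:sep}

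We begin with a lower bound for $f$ at a single point.

\begin{lem}\label{lem:point}
Let $L\in[0,n/2]$ be an integer. Condition on all coefficients of $f$ except those of $T^{L+iX^{105}}$ with $1\le i\le X^2$. For every place $v$ and every $w$ with $0<|w|_v\le e^{-\delta/2}$, the conditional probability that
\begin{equation}\label{eq:tiny}
|f(w)|_v<\tfrac12e^{-m}|w|_v^{L+X^{107}}
\end{equation}
is at most $(1-\eps)^{X^2}$.
\end{lem}

\begin{proof}
Two different choices of the free coefficients change $f(w)$ by $\sum_ic_iw^{L+iX^{105}}$, where the $c_i\in[-2H,2H]$ are integers, not all zero. The first non-zero $c_i$ has $|c_i|_v\ge1/(2H)$, whereas $|w|_v^{X^{105}}\le e^{-X^2/2}$. So the first non-zero term dominates, and the sum has absolute value $\ge e^{-m}|w|_v^{L+X^{107}}$. Hence at most one choice satisfies \eqref{eq:tiny}.
\end{proof}

The next argument uses the fact that an almost critical value of a polynomial is close to a true critical value, as in Yomdin's quantitative Sard theorem \cite{Yom}.

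\begin{proof}[Proof of Proposition \ref{prop:sep}]
Let $L=X^{400}$. Write $f=g+h$, where $h$ consists of the terms that are left free in Lemma \ref{lem:point}. Outside an event of probability $\le(1-\eps)^{X^2}$, one of the coefficients of $T,\dots,T^{X^2}$ in $g$ is non-zero. Fix such a $g$. Then $g'=T^{j_0}g_1$, with $j_0<X^2$, $g_1(0)\neq0$ and $\|g_1\|_1\le e^m$.

Suppose that $A$ fails to be separated at a large root $\beta=1/z$ at the place $v$. We drop the subscript $v$. We claim that \eqref{eq:tiny} holds at some root $w$ of $g_1$ with $|w|\le e^{-\delta/2}$. There are at most $m$ possible places and at most $n$ such roots at each, and they depend only on $g$. So the proposition will follow from the claim and Lemma \ref{lem:point}.

We have $A'(\beta)=-\beta^{n-2}f'(z)$ and $e^{-m}\le|z|\le e^{-\delta}$. Thus $|f'(z)|\le e^{2m-Y}\le|z|^L$, and so
\begin{equation}\label{eq:gprime}
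|g'(z)|\le|f'(z)|+|h'(z)|\le e^m|z|^L.
\end{equation}

Let $s$ be the minimum of $1$ and the distances from $z$ to the roots $w_i$ of $g_1$. By \eqref{eq:mass} applied to $g_1^*$, we have $\sum_i\log^+(1/|w_i|)\le m$. In particular, at most $R=2m/\delta=4X^{104}$ of the roots satisfy $|w_i|\le e^{-\delta/2}$. Call these the inner roots. Let us show that
\begin{equation}\label{eq:lower}
|g_1(z)|\ge e^{-X^{208}}s^R.
\end{equation}

If $v$ is finite, write $g_1(z)=g_1(0)\prod_i(1-z/w_i)$. We have $|g_1(0)|\ge e^{-m}$. Each inner root contributes a factor of absolute value $\ge s$, and each other root a factor of absolute value $1$.

If $v=\infty$, write $g_1(T)=G(T)\prod_{|w_i|<1}\frac{T-w_i}{1-\overline{w}_iT}$. The polynomial $G$ has no zeros in the open unit disc, it is bounded there by $e^m$, and $|G(0)|\ge1$. Harnack's inequality for $m-\log|G|$ gives $\log|G(z)|\ge-O(m/\delta)$. Each inner root contributes a factor of modulus $\ge s/2$. For the other roots we have $|z-w_i|\gg\delta$, and we use the identity
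\begin{equation}\label{eq:blaschke}
\Big|\frac{1-\overline{w}z}{z-w}\Big|^2=1+\frac{(1-|z|^2)(1-|w|^2)}{|z-w|^2}.
\end{equation}
It shows that their factors have product $\ge\exp(-O(m/\delta^2))$. Since $m/\delta^2=2X^{207}$, this proves \eqref{eq:lower}.

Comparing \eqref{eq:gprime} with \eqref{eq:lower}, and using $e\le|z|^{-1/\delta}$, we get $s^R\le|z|^{L/2}$. Hence a root $w$ of $g_1$ nearest to $z$ satisfies
\[
|z-w|=s\le|z|^{X^{295}}\le e^{-X^{190}}|z|.
\]
In particular, $|w|\le e^{-\delta/2}$. If $s=0$, then $f(w)=0$ and the claim holds. Otherwise,
\[
g'(z+y)=g'(z)\prod_{\omega}\Big(1+\frac{y}{z-\omega}\Big),
\]
where $\omega$ runs over the roots of $g'$, all of which satisfy $|z-\omega|\ge s$.

If $v=\infty$, all but $R+X^2$ of these roots have $|z-\omega|\gg\delta$. The product therefore has modulus $\le2^{R+X^2+1}$ for $|y|\le s$. If $v$ is finite, its coefficient of $y^i$ has absolute value $\le s^{-i}$, and integrating term by term loses at most a factor $n$. In both cases,
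\[
|g(w)-g(z)|\le2^{R+X^2+1}s\,|g'(z)|.
\]
We also have $|h(w)-h(z)|\le e^ms|z|^L$. Since $f(z)=0$, it follows that
\[
|f(w)|\le e^{X^{105}}s|z|^L\le|z|^{L+X^{294}}\le2|w|^{L+X^{294}}.
\]
This implies \eqref{eq:tiny}, and the claim is proved.
\end{proof}

\section{The partial Mahler measure}\label{sec:mahler}

Proposition \ref{prop:mahler} amounts to a lower bound for the mean of $\log|f|$ on certain circles. Nazarov, Nishry and Sodin \cite{NNS} proved bounds of this kind in expectation for Rademacher series. We need one that holds with high probability and allows arbitrary shifts. We use two standard facts about independent uniform signs $\xi_1,\dots,\xi_N$.

The first is Erd\H os's form of the Littlewood--Offord lemma \cite{Erd}. If $c_1,\dots,c_N$ are real and $|c_j|\ge\tau>0$, then $\sum\xi_jc_j$ lies in any given interval of length $\tau$ with probability $\ll N^{-1/2}$.

The second is a concentration inequality \cite[Theorem 5.3]{BLM}. Let $\Phi$ be a real function on $\{\pm1\}^N$, and let $D_j\Phi$ be its change when the $j$-th sign is flipped. If $\sum_j(D_j\Phi)^2\le V$ everywhere, then
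\begin{equation}\label{eq:conc}
\P(\Phi>\E\Phi+1)\le e^{-1/V}.
\end{equation}

\begin{lem}\label{lem:jensen}
Assume the hypotheses of Proposition \ref{prop:mahler}. Let $i\in[1,m+1]$ be an integer and let $r=e^{-i/k}$. With probability $1-O_\eps(e^{-2X})$, we have
\[
\frac1n\sum_{\zeta^n=1}\log|f(r\zeta)|\ge\log\big(\sigma\sqrt{\eps k}\big)-i-O(1),
\]
where the last implied constant is absolute.
\end{lem}

\begin{proof}
By Lemma \ref{lem:point} with $L=0$, outside an event of probability $\le n(1-\eps)^{X^2}$ we have
\begin{equation}\label{eq:floor}
|f(r\zeta)|\ge e^{-4X^8}\qquad\text{whenever }\zeta^n=1.
\end{equation}

We may sample each random coefficient by drawing two independent values and choosing between them with a uniform sign. For the coefficient of $T^j$ in $f$, let $\xi_j$ be this sign, and let $d_j$ be the distance between the two values. By \eqref{eq:spread} and Chernoff's bound, outside an event of probability $\le e^{-\eps k/32}$, at least $k_0=\eps k/8$ indices $j\in[1,k]$ have $d_j\ge\sigma$. Fix pairs of values for which this is so.

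For these indices, the numbers $r^jd_j/2$ lie in $[\tau,H]$, where $\tau=\sigma e^{-i}/2$. This range is covered by the intervals $[2^s\tau,2^{s+1}\tau)$ with $0\le s<5X$. Since $\sum_{0\le s<5X}(2^{-s-2}+1/(10X))\le1$, one of these intervals accounts for a set $J$ of
\[
N\ge k_0\Big(2^{-s-2}+\frac1{10X}\Big)
\]
indices. Put $U=2^s\tau\sqrt N$. Then $N\ge X^{98}$ and $\frac12\tau\sqrt{k_0}\le U\le e^m$.

Condition on all signs outside $J$. We then have
\[
Z(\zeta):=\frac{f(r\zeta)}{U}=Z_0(\zeta)+\sum_{j\in J}\xi_jc_j\zeta^j,
\qquad N^{-1/2}\le c_j\le2N^{-1/2},
\]
with $Z_0$ fixed. For each $\zeta$, either the real parts or the imaginary parts of at least half of the $c_j\zeta^j$ have size $\ge(2N)^{-1/2}$. Erd\H os's lemma thus gives
\begin{equation}\label{eq:smallball}
\P(|Z(\zeta)|\le y)\ll y\qquad\text{for }y\ge N^{-1/2}.
\end{equation}

Let $\theta=X^{-18}$, and define
\[
\Psi(z)=(|z|^2+\theta^2)^{-1/4},\qquad\Phi=\frac1n\sum_{\zeta^n=1}\Psi(Z(\zeta)).
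\]
As $\theta\ge N^{-1/2}$, relation \eqref{eq:smallball} shows that $\E\Phi\ll1$. The first and second derivatives of $\Psi$ are $O(\theta^{-3/2})$ and $O(\theta^{-5/2})$. Viewing $\nabla\Psi$ as a complex number, we obtain from Taylor's formula that
\[
|D_j\Phi|\ll N^{-1/2}\bigg|\frac1n\sum_{\zeta^n=1}\overline{\nabla\Psi(Z(\zeta))}\,\zeta^j\bigg|+\frac{\theta^{-5/2}}{N}.
\]
By Bessel's inequality, $\sum_{j\in J}(D_j\Phi)^2\ll\theta^{-5}/N\le X^{-8}$. So \eqref{eq:conc} gives $\Phi\ll1$ with probability $1-O(e^{-2X})$.

Finally, $\log(1/|z|)\le3\Psi(z)$ whenever $|z|\ge e^{-X^9}$, as one sees by treating $|z|\le\theta$ and $|z|>\theta$ separately. By \eqref{eq:floor}, this applies to every $Z(\zeta)$. The mean of $\log|f(r\zeta)|$ is therefore at least $\log U-3\Phi$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mahler}]
We may assume that the bound of Lemma \ref{lem:jensen} holds for all $i\le m+1$. Let $\beta_1,\dots,\beta_n$ be the complex roots of $A$ in decreasing order of modulus. Let $i$ be the least positive integer with $|\beta_k|\le e^{i/k}$, and put $r=e^{-i/k}$. By \eqref{eq:mass}, we have $i\le m+1$.

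Since $f(T)=a_n\prod_j(1-\beta_jT)$, we have
\begin{align*}
\frac1n\sum_{\zeta^n=1}\log|f(r\zeta)|
&=\log|a_n|+\frac1n\sum_{j\le n}\log|1-(r\beta_j)^n|\\
&\le\log|2a_n|+\sum_{j\le k}\log^+|r\beta_j|.
\end{align*}
For $j\le k$, the minimality of $i$ gives $\log^+|\beta_j|\ge(i-1)/k$. Hence $\log^+|r\beta_j|\le\log^+|\beta_j|-(i-1)/k$. The right-hand side above is thus at most $\log M_k(A)-i+2$. Comparing with Lemma \ref{lem:jensen} finishes the proof.
\end{proof}

\part{Irreducibility}

\section{Factors of small degree}\label{sec:small}

\begin{proof}[Proof of Proposition \ref{prop:small}(a)]
Every irreducible factor of $A$ may be taken primitive in $\Z[T]$ with positive leading coefficient, and it then has Mahler measure $\le e^m$. We first count such polynomials of degree $d\le n$.

Suppose that two of them, $B_1\ne B_2$, are congruent modulo an integer $Q\ge1$. Row operations in the Sylvester matrix show that $Q^d$ divides their resultant. Mahler's inequality \cite{Mah} states that $|\mathrm{disc}\,G|\le D^DM(G)^{2D-2}$ for $G$ of degree $D$. Hence
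\[
Q^{2d}\le\mathrm{Res}(B_1,B_2)^2\le|\mathrm{disc}(B_1B_2)|\le(2d)^{2d}e^{8dm}.
\]
This is false for $Q=\lceil e^{6m}\rceil$, so there are at most $Q^{d+1}$ such polynomials. In all, there are $\exp(O(n^{0.991}))$ candidates of degree $\le n^{0.99}$.

Let $B\ne T$ be a non-cyclotomic candidate and let $\alpha$ be one of its roots. Dobrowolski \cite{Dob} proved that $\log M(B)\gg(\log n)^{-3}$, and that $\alpha^p$ has smaller degree than $\alpha$ for at most $\log n/\log2$ primes $p$. So there is a prime $p\in[X^{3/2},2X^{3/2}]$ for which $\alpha^p$ has the same degree as $\alpha$. Its minimal polynomial over $\Z$ then has Mahler measure $M(B)^p>2nH$.

Fix the $a_j$ with $p\nmid j$. If two choices of the remaining random coefficients both gave multiples of $B$, their difference would be $V(T^p)$ with $V\neq0$, $V(\alpha^p)=0$ and $M(V)\le\|V\|_1\le2nH$. This is impossible. Therefore
\[
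\P(B|A)\le(1-\eps)^{\lfloor(n-1)/p\rfloor}\le\exp(-n^{0.998}),
\]
and we sum over the candidates.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}(b)]
Let $\Phi_l$ be the $l$-th cyclotomic polynomial, and suppose that $\varphi(l)\le n/2$. Recall that $\varphi(l)\ge\sqrt{l/2}$.

The relation $\Phi_l|A$ determines $a_1,\dots,a_{\varphi(l)}$ in terms of the other coefficients. So it has probability $\le(1-\eps)^{\varphi(l)}$, and the indices $l>\sqrt n$ contribute $O_\eps(1/n)$ in total.

For $l\le\sqrt n$, consider the independent sums $S_i=\sum_{j\equiv i\ (\mathrm{mod}\ l)}a_j$ with $0\le i<l$. The relation $\Phi_l|A$ determines $S_0,\dots,S_{\varphi(l)-1}$ in terms of the other sums. By the Kolmogorov--Rogozin inequality \cite{Rog}, a sum of $N$ independent integer variables with atoms $\le1-\eps$ has atoms $\ll(\eps N)^{-1/2}$. Hence
\[
\P(\Phi_l|A)\le\big(Cl/(\eps n)\big)^{\varphi(l)/2}
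\]
with $C$ absolute. The finitely many $l$ with $\varphi(l)<4$ contribute $O_\eps(n^{-1/2})$. The others contribute at most $\sum_{\varphi(l)\ge4}n^{-\varphi(l)/6}\ll n^{-2/3}$.
\end{proof}

\section{Equidistribution of the roots of a factor}\label{sec:equi}

The roots of an irreducible polynomial of small height are evenly distributed around the unit circle. We prove the version that we need by the usual discriminant argument; compare \cite{Bil,FRL}.

\begin{lem}\label{lem:equi}
Let $B\in\Z[T]$ be irreducible of degree $d\in[n^{0.99},n]$, with $M(B)\le e^m$. Let $\alpha$ run over its complex roots.
\begin{enumerate}
\item If $\deg h\le\ell$ and $\|h\|_2\le W$, then $\sum_\alpha\log^+(|h(\alpha)|/W)\le2d$.
\item If $|x|\le e^{-\delta}$, and $\sum'$ omits at most $k$ roots, then $\sum'_\alpha\log|1-\alpha x|\le O(\sqrt{nm}/\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $u_\alpha=\alpha/|\alpha|$, $\lambda_\alpha=|\log|\alpha||$ and $\tilde\alpha=u_\alpha e^{-\lambda_\alpha}$. Applying \eqref{eq:mass} to $B$ and $B^*$ gives $\sum\lambda_\alpha\le2m$.

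Let $r=1-1/n$. By \eqref{eq:blaschke}, and because $|1-w|\le|1/r-w|$ for $|w|\le1$, any two roots satisfy
\[
\frac{|\alpha-\alpha'|}{\max\{1,|\alpha|\}\max\{1,|\alpha'|\}}
\le\big|1-\tilde\alpha\overline{\tilde\alpha'}\big|
\le r^{-1}\big|1-r\tilde\alpha\overline{\tilde\alpha'}\big|.
\]
We insert this in the inequality $|\mathrm{disc}\,B|\ge1$. We also add the diagonal terms, each of which is $\ge-\log n$. This gives
\[
0\le O(nm)+\sum_{\alpha,\alpha'}\log\big|1-r\tilde\alpha\overline{\tilde\alpha'}\big|
=O(nm)-\sum_{j\ge1}\frac{r^j}{j}\Big|\sum_\alpha\tilde\alpha^j\Big|^2.
\]
Since $|u_\alpha^j-\tilde\alpha^j|\le j\lambda_\alpha$, we deduce that
\begin{equation}\label{eq:weyl}
\sum_\alpha u_\alpha^j\ll j\sqrt{nm}\qquad(j\ge1),
\end{equation}
the case $j>n$ being trivial.

(a) Opening the square and using \eqref{eq:weyl}, we find that
\[
\sum_\alpha|h(u_\alpha)|^2\le\big(d+O(\ell^2\sqrt{nm})\big)W^2\le2dW^2.
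\]
In addition, $|h(\alpha)-h(u_\alpha)|\le\ell W(e^{\ell\lambda_\alpha}-1)$. By Bernoulli's inequality,
\[
1+|h(\alpha)|/W\le\big(1+|h(u_\alpha)|/W\big)e^{\ell^2\lambda_\alpha}.
\]
We take logarithms and apply the Cauchy--Schwarz inequality. The sum in (a) is then at most $\sqrt2\,d+2\ell^2m\le2d$.

(b) Expanding the logarithm and using \eqref{eq:weyl} gives $\sum_\alpha\log|1-u_\alpha x|\ll\sqrt{nm}/\delta$. Since $|1-u_\alpha x|\ge\delta/2$, omitting $k$ terms increases this sum by at most $k\log(2/\delta)$. The same lower bound and Bernoulli's inequality give $|1-\alpha x|\le|1-u_\alpha x|e^{2\lambda_\alpha/\delta}$. The claim follows.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

We may assume that $\#\CF\ge2$. Then $1\le q\le\min\{W,2H\}$, and hypothesis (b) gives $W\le e^{2m}$. All members of $\CF$ have the same leading coefficient, which we call $a$.

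\subsection{Matching the large roots}

\begin{lem}\label{lem:match}
Let $F,\tilde F\in\CF$, and let $\beta$ be a large root of $F$ at $v$.
\begin{enumerate}
\item The root $\beta$ is simple, and $|\alpha-\beta|_v\ge e^{-2Y}$ for every other root $\alpha$ of $F$.
\item The polynomial $\tilde F$ has a root within distance $e^{2Y}|\beta|_v^{-n}$ of $\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The root is simple because $F$ is separated. We may assume that $|\alpha-\beta|_v\le1/n$. We have
\[
0=\frac{F(\alpha)-F(\beta)}{\alpha-\beta}=F'(\beta)+(\alpha-\beta)D,
\]
where $D$ is a sum of at most $n^3$ monomials in $\alpha,\beta$ of degree $\le n$, each multiplied by a coefficient of $F$. Thus $|D|_v\le e^{m+1}|\beta|_v^n$, and so $|\alpha-\beta|_v\ge e^{-Y-m-1}$.

(b) The polynomial $\tilde F-F$ and its derivative are bounded at $\beta$ by $e^{m(\ell+1)}$. Since $|\beta|_v^n\ge e^{\delta n}$, we get
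\[
|\tilde F(\beta)|_v\le e^{m(\ell+1)}
\qquad\text{and}\qquad
|\tilde F'(\beta)|_v\ge\tfrac12e^{-Y}|\beta|_v^n.
\]
The partial fraction expansion of $\tilde F'/\tilde F$ shows that $\tilde F$ has a root within $n|\tilde F(\beta)/\tilde F'(\beta)|_v$ of $\beta$.
\end{proof}

We now mark some roots of $F_0$. For a prime $p$, let $\CC_p$ be the set of all its large roots at $p$. Let $\CC_\infty$ consist of those of its $k$ largest complex roots that have modulus $\ge e^{2\delta}$. Then $\sum_v\#\CC_v\le m/\delta$.

The distance in Lemma \ref{lem:match}(b) is at most $e^{-\sqrt n}$, which is far smaller than $e^{-2Y}$. Any root of $F\in\CF$ this close to some $\beta\in\CC_v$ is large. By the lemma, there is exactly one such root, and we call it $\beta_F$. The map $\beta\mapsto\beta_F$ is injective, and
\begin{equation}\label{eq:away}
|\alpha-\beta|_v\ge\tfrac12e^{-2Y}\qquad\text{for every root }\alpha\ne\beta_F\text{ of }F.
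\end{equation}
At a prime $p$, we may exchange the roles of $F$ and $F_0$. So the map is a bijection from $\CC_p$ onto the set of large roots of $F$ at $p$. By uniqueness, it commutes with $\mathrm{Gal}(\overline{\Q}_p/\Q_p)$.

\subsection{Types of factors}
For each $F\in\CF$ that has an irreducible factor of degree $d\in[n^{0.99},n/2]$, choose one such factor $B\in\Z[T]$, taken primitive. Different members of $\CF$ give coprime factors, because their difference has degree $\le\ell<d$. The \emph{type} of $F$ consists of $d$ and the sets
\[
S_v=\{\beta\in\CC_v:B(\beta_F)=0\}.
\]

There are at most $2^k$ choices for $S_\infty$. Each $S_p$ is a union of Galois orbits. The product of $|\beta|_p$ over an orbit in $\CC_p$ is at least $p$, while the product over all of $\CC_p$ is at most $1/|a|_p$. Hence the family $(S_p)_p$ can be chosen in at most $|a|\le H$ ways, and there are at most $n2^kH$ types.

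If the proposition is false, there are therefore $K=n$ members $F_1,\dots,F_K$ of $\CF$ of the same type. Let $B_1,\dots,B_K$ be their factors. Note that $M(B_i)\le e^m$. At the place $v$, we call the roots $\beta_{F_i}$ with $\beta\in S_v$ \emph{tied}, and all other roots of $B_i$ \emph{free}. A free root of $B_i$ differs from $\beta_{F_i}$ for every $\beta\in\CC_v$.

\subsection{A lemniscate for the free roots}
Define
\[
\Gamma_v=\log|a|_v+\sum_{\beta\in\CC_v}\log|\beta|_v,\qquad
\tau_\infty=We^{-\Gamma_\infty},\qquad
\tau_p=|q|_pe^{-\Gamma_p}.
\]
We have $0\le\Gamma_\infty\le m$ and $\log|a|_p\le\Gamma_p\le0$. So $\tau_p=1$ for $p\nmid aq$, and $\sum_v|\log\tau_v|\ll m$.

Clearly $\Gamma_\infty\ge\log M_k(F_0)-2k\delta$. Next, write $F_0=\sum c_jT^j$. Since the Gauss norm is multiplicative,
\[
\max_j|c_j|_pe^{\delta j}=|a|_p\prod_{\beta}\max\{e^\delta,|\beta|_p\}\le e^{\Gamma_p+\delta n},
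\]
where $\beta$ runs over all roots of $F_0$ at $p$. Restricting to $j\ge n-\ell$ gives $\Gamma_p\ge\log|q^+(F_0)|_p-\ell\delta$. We use this for the at most $m$ primes dividing $a$, and we note that $\Gamma_p=0$ for the others. Hypothesis (b) now yields
\begin{equation}\label{eq:tau}
\sum_v\log\tau_v\le\log\frac Wq-\log\frac{M_k(F_0)}{q^+(F_0)}+2\le-5.
\end{equation}

\begin{lem}\label{lem:lemniscate}
There are monic polynomials $P_v$ of degree $n$, over $\C$ or $\overline{\Q}_p$, such that for every $i\le K$,
\[
\sum_v\ \sum_{\alpha}\log^+\frac{|P_v(\alpha)|_v}{\tau_v}\le2d+O(n^{4/5}),
\]
where $\alpha$ runs over the free roots of $B_i$ at $v$.
\end{lem}

\begin{proof}
We take
\[
P_\infty=\frac{F_0}{a}\prod_{\beta\in\CC_\infty}\frac{T-1/\overline\beta}{T-\beta},
\qquad
P_p=\frac{F_0}{a}\prod_{\beta\in\CC_p}\frac{T}{T-\beta}.
\]
Put $h=F_0-F_i$, so that $F_0(\alpha)=h(\alpha)$ for all roots $\alpha$ of $B_i$.

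At a prime $p$, a free root $\alpha$ is not large. Thus $|\alpha-\beta|_p=|\beta|_p$ for $\beta\in\CC_p$, and
\[
|P_p(\alpha)|_p=e^{-\Gamma_p}|h(\alpha)|_p|\alpha|_p^{\#\CC_p}\le\tau_p\max\{1,|\alpha|_p\}^{\ell+m/\delta}.
\]
By \eqref{eq:mass}, the primes contribute at most $(\ell+m/\delta)m$ in total.

At infinity, we have
\[
\frac{|P_\infty(\alpha)|}{\tau_\infty}=\frac{|h(\alpha)|}{W}\prod_{\beta\in\CC_\infty}\Big|\frac{1-\overline\beta\alpha}{\alpha-\beta}\Big|.
\]
The first factor contributes at most $2d$, by Lemma \ref{lem:equi}(a). Now fix $\beta$, and consider the logarithm of the corresponding factor. By \eqref{eq:blaschke}, it is $\le0$ if $|\alpha|\le1$, and it is $O(\delta^{-2}\log|\alpha|)$ if $1<|\alpha|<e^\delta$. For the at most $m/\delta$ remaining roots, it is $O(Y)$ by \eqref{eq:away}. These factors therefore contribute at most $O(km\delta^{-2}+kmY/\delta)=O(X^{606})$.
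\end{proof}

\subsection{The product formula}
The $Kd$ roots of $B_1\cdots B_K$ are distinct. Hence
\[
\Delta=\prod_{\alpha\ne\alpha'}(\alpha-\alpha'),
\]
taken over ordered pairs of these roots, is a non-zero rational number. Fix a place $v$, and put $s_v=\#S_v$ and $\gamma_v=\sum_{\beta\in S_v}\log|\beta|_v$. We bound the contribution to $\log|\Delta|_v$ of three kinds of pairs.

\smallskip
\emph{Two tied roots.} If they are $\beta_{F_i}$ and $\beta_{F_j}$ for the same $\beta$, their distance is at most $2e^{2Y}|\beta|_v^{-n}$. In any case it is at most $2e^m$. Since $K(K-1)n=K^2(n-1)$, these pairs contribute at most
\begin{equation}\label{eq:tt}
K^2\big(-(n-1)\gamma_v+O(s_vY+s_v^2m)\big).
\end{equation}

\smallskip
\emph{One tied root and one free root.} We write
\[
\log|\beta_{F_j}-\alpha|_v=\log|\beta_{F_j}|_v+\log|1-\alpha/\beta_{F_j}|_v.
\]
At a prime, the last term vanishes. At infinity, its sum over the free roots of each $B_i$ is bounded above by Lemma \ref{lem:equi}(b). So these pairs contribute at most
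\begin{equation}\label{eq:tf}
K^2\big(2d\gamma_v+O(s_v\sqrt{nm}/\delta)\big).
\end{equation}

\smallskip
\emph{Two free roots.} There are $D=K(d-s_v)$ free roots. Up to sign, the product of their differences is the square of their Vandermonde determinant. This determinant does not change if we replace the monomials $T^j$, $0\le j<D$, by the monic polynomials
\[
P_v(T)^{\lfloor j/n\rfloor}\,T^{j-n\lfloor j/n\rfloor}.
\]
Divide the $j$-th column by a scalar of absolute value $\tau_v^{\lfloor j/n\rfloor}$. The entries in the row of $\alpha$ are then bounded by
\[
\max\{1,|\alpha|_v\}^n\max\{1,|P_v(\alpha)|_v/\tau_v\}^{D/n}.
\]
We apply Hadamard's inequality, or the ultrametric inequality at a prime. These pairs thus contribute at most
\begin{equation}\label{eq:ff}
2\log\tau_v\sum_{j<D}\lfloor j/n\rfloor
+2n\sum_\alpha\log^+|\alpha|_v
+\frac{2Kd}{n}\sum_\alpha\log^+\frac{|P_v(\alpha)|_v}{\tau_v}
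+1_{v=\infty}D\log D,
\end{equation}
where $\alpha$ runs over the free roots.

\smallskip
We now sum over $v$. In \eqref{eq:ff}, we have $2\sum_{j<D}\lfloor j/n\rfloor=K^2(d^2/n+O(s_v+1))$. The second term sums to at most $2nKm=2K^2m$, by \eqref{eq:mass}. The third sums to at most $K^2(4d^2/n+O(n^{4/5}))$, by Lemma \ref{lem:lemniscate}. The last is $O(K^2\log n)$. Since $\sum_vs_v\le m/\delta=2X^{104}$ and $\sum_v|\log\tau_v|\ll m$, all error terms in \eqref{eq:tt}--\eqref{eq:ff} add up to $O(K^2n^{4/5})$. The product formula therefore gives
\[
0=\frac1{K^2}\sum_v\log|\Delta|_v\le(2d+1-n)\sum_v\gamma_v+\frac{d^2}{n}\Big(4+\sum_v\log\tau_v\Big)+O(n^{4/5}).
\]
The first term on the right is at most $m$, because $2d\le n$ and $0\le\sum_v\gamma_v\le m$. By \eqref{eq:tau}, the second is at most $-d^2/n\le-n^{0.98}$. This is a contradiction for large $n$, and Proposition \ref{prop:key} is proved.\qed

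\end{document}
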